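\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\io}{\iota}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ncal}{\mathcal N}
\newcommand{\gcal}{\mathcal G}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{defin}[theo]{{\sc Definition}}
\numberwithin{equation}{section}

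\title{Universality of the number variance of random zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the variance, and prove the asymptotic normality, of the number of complex zeros in a domain of a random polynomial with independent non-Gaussian coefficients. More generally, we treat the volume in a domain, and the smooth linear statistics, of the common zeros of any number of random holomorphic sections of a high power of a positive line bundle over a compact K\"ahler manifold. The variance is its Gaussian value plus a multiple of the fourth cumulant of the coefficients, and the multiple is the quantum variance of the orthonormal basis in which the sections are expanded. For $\SU(m+1)$ polynomials the coefficients may be discrete. In one variable, the constant of Forrester--Honner and Shiffman--Zelditch turns out to be universal for generic domains, but not for discs centered at the origin.
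\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the fluctuation of the zeros of random polynomials and holomorphic sections whose coefficients are not Gaussian. We begin with polynomials of one variable. Throughout, $\xi$ is a complex random variable with
\[
\E\xi=0,\qquad \E|\xi|^2=1,\qquad \E|\xi|^p<\infty\quad\text{for all }p,
\]
and we write
\[
\tau=\E\xi^2,\qquad \kappa=\E|\xi|^4-2-|\tau|^2 .
\]
The fourth cumulant $\kappa$ vanishes for Gaussians. It equals $-1$ for a random phase and $-2$ for a random sign. Take independent copies $\xi_j$ of $\xi$, and let $\ncal_N^U$ be the number of zeros in a domain $U\subset\CP^1$ of
\[
p_N(z)=\sum_{j=0}^N\xi_j\binom Nj^{1/2}z^j .
\]
When $\xi$ is a standard complex Gaussian, the mean of $\ncal_N^U$ is proportional to $N$, while the variance is only of order $\sqrt N$. As predicted by Forrester and Honner \cite{FH} and proved by Shiffman and Zelditch \cite{SZ4},
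\begin{equation}\label{perim}
\var(\ncal_N^U)=\sqrt N\left[\frac{\gamma}{8\pi^{3/2}}\,\mathrm{Length}(\pa U)+o(1)\right]
\end{equation}
with $\gamma=\zeta(3/2)$, length being measured in the metric $|dz|/(1+|z|^2)$. The proof rests on exact Gaussian formulas, and one would like to know whether \eqref{perim} is a property of random zeros or of the Gaussian measure. Our first result answers this question.

\begin{theo}\label{number}
Let $U\subset\CP^1$ be a domain with a nonempty $\mathcal C^2$ boundary that misses $0$ and $\infty$. In each of the following cases, \eqref{perim} holds with the stated value of $\gamma$, and $\ncal_N^U$ is asymptotically normal.
\begin{enumerate}
\item[i)] The boundary $\pa U$ is tangent to the circles $|z|=r$ only on a set of zero length, and either $\tau=0$ or $\pa U$ is disjoint from its complex conjugate. Then $\gamma=\zeta(3/2)$.
\item[ii)] $U=\{|z|<r\}$ and $\tau=0$. Then $\gamma=\zeta(3/2)+\E|\xi|^4-2$.
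\item[iii)] $U=\{|z|<r\}$ and $\xi$ is real. Then $\gamma=2\zeta(3/2)+\E\xi^4-3$.
\end{enumerate}
\end{theo}

No regularity of the law of $\xi$ is assumed. For random signs, a disc in the upper half plane has the Gaussian constant $\zeta(3/2)$, and a disc about the origin has the constant $2\zeta(3/2)-2$.

The reason for the exceptional role of the circles $|z|=r$ becomes visible in a more general setting. Let $(L,h)$ be a positive Hermitian holomorphic line bundle over a compact connected complex manifold $M$ of dimension $m$. Give $M$ the K\"ahler form $\om=\frac i2\Theta_h$, with volume form $dV=\om^m/m!$ and Laplacian $\Delta$. For each $N$ fix an orthonormal basis $\{S_j\}$ of $H^0(M,L^N)$. Let $1\le k\le m$, put $n=m-k$, and form the sections
\[
s_a=\sum_j\xi_{aj}S_j\qquad(1\le a\le k),
\]
where the $\xi_{aj}$ are independent copies of $\xi$. If $Z_s$ is the common zero set of $s=(s_1,\dots,s_k)$, counted with multiplicities, we study
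\[
X_N(\chi)=\int_{Z_s}\chi\,\frac{\om^n}{n!}\,,
\]
with the convention that $X_N(\chi)=0$ when $\dim Z_s>n$. There are two kinds of test functions $\chi$, each with an associated compact set $K$ and scale $a_N$:
\begin{itemize}
\item \emph{smooth statistics:} $\chi\in\mathcal C^3(M)$ is real and nonconstant, $K=\operatorname{supp}d\chi$, and $a_N=N^{2k-m-2}$;
\item \emph{volume statistics:} $\chi=1_U$ for a domain $U$ with nonempty $\mathcal C^2$ boundary, $K=\pa U$, and $a_N=N^{2k-m-1/2}$.
\end{itemize}
For $k=m$, the variable $X_N(1_U)$ counts the solutions of a random system in $U$.

A subscript $G$ will refer to standard complex Gaussian coefficients. By \cite{SZ4,SZ5,SZ6}, $a_N^{-1}\var_GX_N(\chi)$ converges for both kinds of statistics. For volume statistics the limit is $\nu_{mk}\vol_{2m-1}(\pa U)$, where $\nu_{mk}$ is a universal constant and $\nu_{m1}=\frac18\pi^{m-5/2}\zeta(m+\frac12)$.

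A non-Gaussian ensemble depends on the basis. Put $\wh\xi(x)=\E\,e^{i\Re(x\xi)}$ for $x\in\C$. We work under either of the following hypotheses.
\begin{enumerate}
\item[(A)] \emph{General bases.} There are $\delta>0$ and a finite set $\Sigma$, disjoint from $K$, such that $\max_j|S_j|=O(N^{m/2-\delta})$ locally uniformly on $M\smallsetminus\Sigma$. Moreover $\tau=0$, and Cram\'er's condition $\limsup_{|x|\to\infty}|\wh\xi(x)|<1$ holds.
\item[(B)] \emph{General coefficients.} $(L,h)$ is $\mathcal O(1)\to\CP^m$ with the Fubini--Study metric, the $S_j$ are the normalized monomials, and $K$ misses the $m+1$ coordinate points. The law of $\xi$ is arbitrary, but if $\tau\ne0$ then $K$ is disjoint from its complex conjugate.
\end{enumerate}
Every basis satisfies $|S_j|=O(N^{m/2})$, so (A) asks only for some power saving over the trivial bound. Haar-random bases have this property almost surely, by the concentration estimates of \cite{SZ3}. Cram\'er's condition holds whenever the law of $\xi$ has an absolutely continuous component.

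\begin{theo}\label{variance}
Assume {\rm(A)} or {\rm(B)}. There is $c>0$ such that, for smooth statistics and for volume statistics,
\[
\var X_N(\chi)=\var_GX_N(\chi)+\kappa\,c_{mk}\,N^{2k-2}\,Q_N(\chi)+O(a_NN^{-c}),
\]
where
\[
Q_N(\chi)=\frac{\pi^{2m-2}}{16N^{2m}}\sum_j\left(\int_M\chi\,\Delta|S_j|^2\,dV\right)^2,\qquad
c_{mk}=k\left(\frac{(m-1)!}{\pi^{k-1}(m-k)!}\right)^2 .
\]
Moreover, $a_N^{-1}\var X_N(\chi)$ is bounded above and below by positive constants for large $N$.
\end{theo}

\begin{theo}\label{AN}
Under the same hypotheses, $\big(X_N(\chi)-\E X_N(\chi)\big)/\sqrt{\var X_N(\chi)}$ converges in distribution to a standard real Gaussian.
\end{theo}

Up to normalization, $Q_N(\chi)$ is the quantum variance of the basis for the observable $\Delta\chi$. Call the sequence of bases \emph{quantum ergodic} if $N^{-m}\sum_j(\int\psi|S_j|^2dV)^2\to0$ for every smooth $\psi$ of mean zero. Call it \emph{uniquely ergodic} if $\max_j|\int\psi|S_j|^2dV|\to0$ for every such $\psi$.

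\begin{cor}\label{QE}
Assume {\rm(A)} with $\Sigma=\emptyset$. Then $\var X_N(\chi)-\var_GX_N(\chi)=o(a_N)$ for all smooth statistics if and only if $\kappa=0$ or the bases are quantum ergodic. If they are uniquely ergodic, the same estimate holds for all volume statistics.
\end{cor}

Monomials are far from ergodic, since each concentrates on an orbit of the compact torus acting on $\CP^m$. For them the correction is as follows.

\begin{cor}\label{toric}
Assume {\rm(B)}.
\begin{enumerate}
\item[i)] If the points at which $\pa U$ is tangent to the torus orbit form a null set in $\pa U$, then $\var X_N(1_U)=a_N\big[\nu_{mk}\vol_{2m-1}(\pa U)+o(1)\big]$.
\item[ii)] If $U$ is torus invariant, the same formula holds with $\nu_{mk}$ replaced by $\nu_{mk}+\frac18\kappa\,c_{mk}\pi^{m-5/2}$.
\item[iii)] If $\chi$ is smooth and $\chi^\circ$ is its average over the torus, then
\[
\var X_N(\chi)=\var_GX_N(\chi)+a_N\left[\tfrac1{16}\kappa\,c_{mk}\pi^{m-2}\|\Delta\chi^\circ\|_2^2+o(1)\right].
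\]
\end{enumerate}
\end{cor}

For Gaussian coefficients, asymptotic normality is due to Sodin and Tsirelson \cite{ST} for smooth statistics in the one-dimensional models, and to Shiffman and Zelditch \cite{SZ4} for smooth statistics in codimension one. Nazarov and Sodin \cite{NS} treated counting statistics in the plane. Guo \cite{Gu} recently settled both kinds of statistics in every codimension. For non-Gaussian coefficients, equidistribution is known in great generality (see \cite{BL,BCM}), and Tao and Vu \cite{TV} proved local universality in one variable. These results do not resolve the scale $\sqrt{a_N}$. As far as we know, the order of magnitude of $\var(\ncal_N^U)$ had not been determined for non-Gaussian coefficients.

More is known about real zeros. A kurtosis correction to the variance of the number of zeros of trigonometric polynomials was found by Bally, Caramellino and Poly \cite{BCP} and extended to discrete laws by Do, Nguyen and Nguyen \cite{DNN}. A central limit theorem for real zeros of Weyl polynomials is in \cite{AgN}. See also \cite{Ka} for non-universal fluctuations of radial zero counts of Kac polynomials.

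Here is an outline of the proofs. The Poincar\'e--Martinelli formula expresses $X_N$ as an integral over $K$ of a singular function of the $1$-jet of $s$. As in \cite{BCP,DNN}, we expand the joint law of the jets at two points around the Gaussian. The difficulty is that a basis section may be spread over all of $M$. Jets at distant points are then dependent, and the corrections are not absolutely summable over pairs of points. We sum them by means of Bessel's inequality, which shows that exactly one of them survives. The same inequality controls the higher cumulants of polynomial statistics, through a contraction argument in the spirit of \cite{NP,MS}. We pass from polynomials to the singular integrand as in \cite{BM}. For discrete laws the expansion requires decay of characteristic functions at all polynomial frequencies. We obtain it from the tails of the multinomial weights, which were also exploited in \cite{TV}, together with the recurrence behind Tur\'an's lemma.

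We do not treat discrete laws in general bases. Nor do we treat $\tau\neq0$ when $K$ meets its conjugate, apart from Theorem \ref{number}(iii), and we have not tried to minimize the number of moments.

\section{Szeg\H o kernels and jets of random sections}

We write $dd^c=\frac i2\pa\bar\pa$, so that $dd^cu\wedge\om^{m-1}/(m-1)!=\frac14\Delta u\,dV$. The letters $C,c$ denote positive constants independent of $N$, which is always large. The notation $O(N^{-\infty})$ means $O(N^{-R})$ for every $R$. Put
\[
\rho=\rho(z,w)=\sqrt N\dist(z,w),\qquad \rho_1=\min(\rho,1).
\]
Let $\Pi_N(z,w)$ be the Szeg\H o kernel, and set
\[
\Pi_N(z)=\sum_j|S_j(z)|^2,\qquad P_N(z,w)=\frac{|\Pi_N(z,w)|}{\sqrt{\Pi_N(z)\Pi_N(w)}}\,.
\]
Choose, measurably in $z$, unitary frames of $L_z$ and $T_zM$. The normalized jets of the basis are
\[
J_j(z)=(\pi/N)^{m/2}\big(S_j(z),\,N^{-1/2}\nabla S_j(z)\big)\in\C^{m+1}.
\]

We use three known facts.
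\begin{enumerate}
\item[(S1)] $\|\sum_jJ_j(z)J_j(w)^*\|\le Ce^{-c\rho}$. This is the exponential estimate of \cite{MM}.
\item[(S2)] For bounded $\rho$, and in suitable frames, this matrix differs by $O(N^{-1/3})$ from the corresponding matrix for the Bargmann--Fock kernel $e^{z\cdot\bar w}$. In particular it is $I+O(N^{-1/3})$ when $z=w$. In rescaled normal coordinates $P_N^2\to e^{-|u-v|^2}$ locally with all derivatives, and $1-P_N^2\ge c\rho^2$ for $\rho\le1$. See \cite{SZ2} and \cite[\S4]{SZ4}.
\item[(S3)] $\Pi_N(z)=(N/\pi)^m(1+O(N^{-1}))$ in $\mathcal C^2(M)$ \cite{Ze}.
\end{enumerate}

For smooth statistics put $A=N^m$ and $d\mu=A\,dV|_K$. For volume statistics put $A=N^{m-1/2}$, and let $\mu$ be $A$ times the surface measure on $K$. In both cases
\begin{equation}\label{growth}
\mu(K)\le CA,\qquad \mu\{w:\rho(z,w)\le r\}\le C\max(r^{2m-1},r^{2m}).
\end{equation}

\begin{lem}\label{bessel}
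Let $u(z)$ be a tensor product of $q\ge1$ vectors in $\ell^2$, each of which is a fixed component of $(J_j(z))_j$ or its conjugate. Then
\[
\int|\langle u(z),v\rangle|^2\,d\mu(z)\le C\|v\|^2,\qquad
\Big\|\int\psi\,u\,d\mu\Big\|^2\le C\int|\psi|^2\,d\mu
\]
for all tensors $v$ and functions $\psi$. In particular, the numbers $b_j=\int|J_j|^2d\mu$ satisfy $b_j\le C$ and $\sum_jb_j\le CA$.
\end{lem}

\begin{proof}
By (S1), $|\langle u(z),u(w)\rangle|\le Ce^{-c\rho}$. By \eqref{growth} and Schur's test, this kernel defines a bounded operator on $L^2(\mu)$. That is the second inequality, and the first is its adjoint. The bound on $b_j$ follows on taking $v$ to be a basis vector. The bound on $\sum b_j$ follows from (S1) with $z=w$.
\end{proof}

\begin{lem}\label{nondeg}
If $\rho\ge N^{-1/20}$, then for all $\la,\la'\in\C^{m+1}$,
\[
\sum_j|\la\cdot J_j(z)+\la'\cdot J_j(w)|^2\ge c\rho_1^6\,(|\la|^2+|\la'|^2).
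\]
\end{lem}

\begin{proof}
For $\rho$ larger than a suitable constant, this follows from (S1) and the diagonal case of (S2). For bounded $\rho$ we have $N^{-1/3}=o(\rho_1^6)$, so it suffices to treat the Bargmann--Fock space, with $z=0$ and $w=(\rho,0,\dots,0)$. There the left side is the squared norm of a linear functional of the jets at $z$ and $w$. Any pair of jets of norm at most one is attained by a combination of $1,z_1,z_1^2,z_1^3$ and $z_a,z_1z_a$ ($a\ge2$) with coefficients $O(\rho_1^{-3})$. Testing the functional on these polynomials gives the bound.
\end{proof}

Fix a compact neighborhood $K_1$ of $K$ and an ample divisor $D$. In case (A), choose both disjoint from $\Sigma$. In case (B), let $D$ be the quadric $\sum Z_a^2=0$, which contains no real points. Choose $K_1$ missing the coordinate points and, if $\tau\neq0$, disjoint from its conjugate. With $\eta=N^{-\delta}$, we then have
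\begin{gather}
\max_j|J_j|\le C\eta\quad\text{on }K_1\cup D,\label{deloc}\\
\tau\sum_jJ_j(z)J_j(w)^{T}=O(N^{-\infty})\quad\text{for }z,w\in K_1\text{ and for }z=w\in D.\label{pseudo}
\end{gather}
In case (A), \eqref{deloc} follows from Cauchy's estimates on balls of radius $N^{-1/2}$, and \eqref{pseudo} is trivial.

In case (B), let $Z\in\C^{m+1}$ be a unit vector representing $z$. Then $|S_\alpha(z)|^2/\Pi_N=\binom N\alpha|Z^\alpha|^2$ is a multinomial probability with parameter $p(z)=(|Z_0|^2,\dots,|Z_m|^2)$. Away from the coordinate points, the largest entry of $p(z)$ stays away from $0$ and $1$. The probability is therefore $O(N^{-1/2})$, and \eqref{deloc} holds with $\delta=1/4$. Since the monomials have real coefficients, \eqref{pseudo} is (S1) at the pair $(z,\bar w)$.

\section{Characteristic functions and smoothing of the coefficients}

\begin{lem}\label{decay}
There are $c,\delta_0>0$ with the following property. Fix $R>0$. Let $z,w\in K_1$ or $z=w\in D$, and let
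\[
x_j=\la\cdot J_j(z)+\la'\cdot J_j(w),\qquad |\la|+|\la'|\le N^R .
\]
Then for $N\ge N_0(R)$,
\[
\prod_j|\wh\xi(x_j)|\le2\exp\big(-c\min\{\|x\|^2,N^{\delta_0}\}\big).
\]
\end{lem}

\begin{proof}
We may assume that $\|x\|\ge1$.

\emph{Case} (A). Here $|\wh\xi(x)|\le\exp(-c\min\{|x|^2,1\})$ on $\C$. The section $v=\sum\bar x_jS_j$ has $L^2$ norm $\|x\|$. By (S1), it is $O(N^{-\infty})$ outside the balls of radius $N^{-1/2}\log^2N$ about $z$ and $w$. Applying Cauchy--Schwarz to $x_j=\langle S_j,v\rangle$ on these balls gives $|x_j|\le N^{-\delta/2}\|x\|$. Hence
\[
\sum_j\min\{|x_j|^2,1\}\ge\frac{\|x\|^2}{\max\{1,N^{-\delta}\|x\|^2\}}=\min\{\|x\|^2,N^\delta\}.
\]

\emph{Case} (B). Index the basis by multi-indices $\alpha$ with $|\alpha|=N$. If $e^{-i\vartheta}\xi$ is almost surely real for some $\vartheta$, put $y_\alpha=\Re(e^{i\vartheta}x_\alpha)$. Otherwise put $y_\alpha=x_\alpha$. In either case there is $c_0>0$ such that
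\[
|\wh\xi(x_\alpha)|\le e^{-c|y_\alpha|^2}\quad\text{whenever }|y_\alpha|\le c_0,
\]
and $\|y\|^2\ge c\|x\|^2$ by \eqref{pseudo}. This proves the lemma if all $|y_\alpha|\le c_0$. Suppose that $|y_\alpha|>c_0$ for some $\alpha$. We shall find at least $cN^{1/4}$ indices with $c\le|y_\alpha|\le c_0$, which will finish the proof.

The number $y_\alpha$ is a sum of at most four terms $\binom N\alpha^{1/2}\pa_v(Z^\alpha)$. Here $Z$ is a unit vector representing one of $z,w,\bar z,\bar w$, and $\pa_v$ is the derivative along a vector $v\in\C^{m+1}$, independent of $\alpha$, with $|v|\le CN^R$. By Hoeffding's inequality for the multinomial law, such a term is $O(N^{-\infty})$ unless $|\alpha-Np(Z)|\le N^{2/3}$. Our points stay away from the coordinate points, so there are $a\ne b$ with $\alpha_a,\alpha_b\ge cN$.

Write $y(r)$ for the value of $y$ at $\alpha+r(e_a-e_b)$, and let $\ell=\lfloor N^{1/4}\rfloor$. The integers $r$ with $|y(r)|>c_0$ lie in two intervals of length $O(N^{2/3})$. After moving $\alpha$ by $O(N^{2/3})$ steps along this line, we may therefore assume that
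\[
|y(0)|>c_0,\qquad |y(r)|\le c_0\quad(1\le r\le8\ell).
\]
On this segment the terms with $|\alpha-Np(Z)|>2N^{2/3}$ are $O(N^{-\infty})$. The others have $|Z_a/Z_b|^2=(\alpha_a/\alpha_b)(1+O(N^{-1/3}))$. Also
\[
\binom N{\alpha+r(e_a-e_b)}=\binom N\alpha\left(\frac{\alpha_b}{\alpha_a}\right)^r\big(1+O(r^2/N)\big).
\]
It follows that, for $0\le r\le8\ell$,
\[
y(r)=(1+o(1))E(r)+O(N^{-\infty}),\qquad E(r)=\sum_{i=1}^4\pi_i(r)\,\sigma_i^{\,r},
\]
where the $\pi_i$ are polynomials of degree at most one and $|\sigma_i|=1+O(N^{-1/3})$.

For each $1\le r\le\ell$, the sequence $E(0),E(r),\dots,E(8r)$ is annihilated by $\prod_i(1-\sigma_i^{-r}\mathsf S)^2$, where $\mathsf S$ is the shift. The coefficients of this operator are bounded, so $|E(0)|\le C\max_{1\le l\le8}|E(lr)|$. An integer has the form $lr$ with $l\le8$ for at most eight values of $r$. Thus $|y(r)|\ge c$ for at least $\ell/8$ integers $r\in[1,8\ell]$, as required.
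\end{proof}

Let $\io=(a,j)$ run over all the coefficients of $s$. The normalized jet of $s$ is the $k\times(m+1)$ matrix
\[
J(z)=\big(f(z),f'(z)\big)=\sum_\io\xi_\io J_\io(z),\qquad f(z)\in\C^k,
\]
where $J_{(a,j)}$ has $J_j$ in row $a$ and zeros elsewhere. By Rosenthal's inequality, each moment of $J(z)$ is bounded.

Fix a large number $B$. Put $t=N^{-B}$, take independent standard complex Gaussians $g_\io$, and define the \emph{smoothed coefficients}
\[
\wt\xi_\io=\sqrt{1-t^2}\,\xi_\io+t\,g_\io .
\]
Their moments are bounded, and their fourth cumulant is $\kappa+O(t^2)$. Let $\wt s$ be the corresponding $k$-tuple of sections. \emph{From now on $J$ and $f$ refer to $\wt s$.} Put
\[
\Phi_{z,w}(\la,\la')=\E\exp\big(i\Re(\la\cdot J(z)+\la'\cdot J(w))\big),\qquad \Phi_z(\la)=\Phi_{z,w}(\la,0),
\]
and $x_\io=\la\cdot J_\io(z)+\la'\cdot J_\io(w)$.

\begin{lem}\label{density}
Let $z,w$ be as in Lemma \ref{decay}, and fix $R,\ep>0$.
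\begin{enumerate}
\item[i)] Let $(\la,\la')$ range over a linear subspace on which $\|x\|\ge N^{-R}(|\la|+|\la'|)$, with Lebesgue measure normalized by the norm $\|x\|$. Then $\int|\Phi_{z,w}|\le C$, and the integral over $\{\|x\|\ge N^\ep\}$ is $O(N^{-\infty})$.
\item[ii)] The density of $J(z)$ and the density of $f(z)$ are bounded by $C$.
\item[iii)] For $z\ne w$ in $K_1$, the density of $(f(z),f(w))$ is at most $C\rho_1^{-2k(1+\ep)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\|x\|\le N^{B+1}$, apply Lemma \ref{decay} to the row that contributes most to $\|x\|$. For larger $\|x\|$, use $|\Phi_{z,w}|\le e^{-t^2\|x\|^2/4}$. This gives (i), and (ii) follows from (S2) by Fourier inversion.

The Gram determinant of the values at $z$ and $w$ of one section is at least $c\rho_1^2$, by (S2) and Lemma \ref{nondeg}. So (i) bounds the density in (iii) by $C\rho_1^{-2k}$ when $\rho\ge N^{-2B/\ep}$. For smaller $\rho$, the Gaussian factor alone gives the bound $Ct^{-4k}\rho^{-2k}\le C\rho^{-2k(1+\ep)}$.
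\end{proof}

The next lemma shows that smoothing does not affect our theorems.

\begin{lem}\label{stable}
Let $X_N$ and $\wt X_N$ be the statistics of $s$ and $\wt s$. If $B$ is large enough, then $\E|X_N-\wt X_N|^2=O(N^{-2m-2})$.
\end{lem}

\begin{proof}
In this proof $C_0$ denotes various exponents that do not depend on $B$. Put $\theta=N^{-B/3}$, and let $\sigma(z)$ be the least singular value of the $k\times m$ matrix $f'(z)$. Let $\gcal$ be the event that all $|\xi_\io|,|g_\io|\le N$ and that $|f|+\sigma\ge\theta$ on $K_1\cup D$.

The first condition fails with probability $O(N^{-\infty})$. When it holds, $|J|$ and the Lipschitz constant of $|f|+\sigma$ are at most $N^{C_0}$. If the second then fails, we have $|f|+\sigma\le2\theta$ at one of the $O(N^{C_0}\theta^{-2m})$ points of a suitable net. At such a point, some row of $f'$ lies within $C\theta$ of the span of the other rows. By Lemma \ref{density}(ii), this has probability $O(N^{C_0}\theta^{2k}\theta^{2(m-k+1)})$ at each point. Therefore $\PP(\gcal^c)=O(N^{C_0}\theta^2)$.

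On $\gcal$, consider the family $s^u=\wt s-ut\,s^G$, $|u|<2$, where $s^G$ has coefficients $g_\io$. It joins $\wt s$ to a multiple of $s$, and each member satisfies the transversality condition with $\theta/2$ in place of $\theta$. A component of $Z_{s^u}$ of dimension greater than $n$ would meet $D$, so there is none. The cycles $Z_{s^u}$ are thus the slices of an analytic cycle over the disc, and they vary continuously \cite{Ki}.

Let $\psi$ be a $\mathcal C^1$ function with $d\psi$ supported in the interior of $K_1$. The differential of $u\mapsto\int_{Z_{s^u}}\psi\,\om^n$ is the fiber integral of $d\psi\wedge\om^n$. Over $K_1$ the fibers are smooth and move with normal speed at most $N^{C_0}t/\theta=N^{C_0}\theta^2$. Their total volume is $O(N^k)$. Hence
\begin{equation}\label{move}
|X_N(\psi)-\wt X_N(\psi)|\le CN^{C_0}\theta^2\|d\psi\|_\infty\quad\text{on }\gcal .
\end{equation}

For a volume statistic, choose $\psi^-\le1_U\le\psi^+$ with $|d\psi^\pm|\le C/\theta$ and $\psi^\pm=1_U$ outside the $\theta$-neighborhood $V$ of $\pa U$. By \eqref{move},
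\[
|X_N(1_U)-\wt X_N(1_U)|\le C\vol_{2n}(Z_{\wt s}\cap V)+CN^{C_0}\theta\quad\text{on }\gcal .
\]
On $\gcal$, the co-area formula bounds this volume by $N^{C_0}\liminf_{r\to0}r^{-2k}\vol\{z\in V:|f(z)|<r\}$. By Fatou's lemma and Lemma \ref{density}(ii), the expectation of that bound is $O(N^{C_0}\theta)$.

Both statistics are always $O(N^k)$. For either kind of test function we conclude that $\E|X_N-\wt X_N|^2=O(N^{C_0}\theta)$, and we choose $B$ accordingly.
\end{proof}

Since $a_N\ge N^{-m}$, it suffices to prove Theorems \ref{variance} and \ref{AN} for the smoothed coefficients. We use these throughout \S\S\ref{s-local}--\ref{s-normal} and drop the tilde. The standard Gaussian ensemble satisfies all the estimates above as well.

\section{A local formula for the fluctuations}\label{s-local}

Write a $k\times(m+1)$ matrix as $y=(y_0,y')$, with $y_0\in\C^k$.

\begin{defin}
A real measurable function $F(y)$ is \emph{admissible} if $F(e^{i\vartheta}y)=F(y)$ for all real $\vartheta$ and
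\[
|F(y)|\le C(1+|y|)^p\,|y_0|^{1-2k}
\]
for some $p$. A \emph{local statistic} is a random variable
\[
Y=\int_KF_z(J(z))\,d\mu(z),\qquad F_z=\sum_lh_l(z)F_l,
\]
where the $F_l$ are finitely many fixed admissible functions, and the $h_l$ are real measurable functions bounded uniformly in $N$.
\end{defin}

Real polynomials invariant under $y\mapsto e^{i\vartheta}y$ are admissible. Admissible functions need not be square integrable, but the following bound is a sufficient substitute.

\begin{lem}\label{moment}
There is $q>1$ such that, for admissible $F,F'$ and $z\ne w$ in $K_1$,
\[
\|F(J(z))\|_{L^q}\le C,\qquad \|F(J(z))F'(J(w))\|_{L^q}\le C\rho_1^{-2m+3/2}.
\]
\end{lem}

\begin{proof}
Let $\ep>0$ be small, and put $a=2k-1+\ep$ and $r_0=\rho_1^{1+\ep}$. By Lemma \ref{density}, $\E|f(z)|^{-a}\le C$, and
\[
\PP\big(|f(z)|\le r,\ |f(w)|\le r'\big)\le Cr^{2k}\min\{1,(r'/r_0)^{2k}\}.
\]
Sum over dyadic $r\le r'\le1$, and over the symmetric range. Since $k<a<2k$, we obtain
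\[
\E\,|f(z)|^{-a}|f(w)|^{-a}\le Cr_0^{2k-2a}=C\rho_1^{-(1+\ep)(2k-2+2\ep)}\le C\rho_1^{-2m+3/2}.
\]
All moments of $J$ are bounded, so H\"older's inequality gives the lemma for any $q<a/(2k-1)$.
\end{proof}

By \eqref{growth}, the integral of $\rho^{-2m+3/2}$ over $\{w:\rho\le r\}$ is $O(r^{1/2})$ for $r\le1$. In particular, every local statistic has $\E Y^2\le CA^2$.

\begin{prop}\label{local}
There is a local statistic $Y$ such that almost surely
\[
X_N(\chi)=\const+(a_N/A)^{1/2}\,Y,
\]
with a nonrandom constant.
\end{prop}

\begin{proof}
The coefficients have a density, so $Z_s$ is almost surely cut out transversally. Put $\varphi=\log|f|^2$. Off $Z_s$, define
\[
\Omega=dd^c\varphi+N\om=\frac i2\left(\frac{\sum_a\nabla s_a\wedge\overline{\nabla s_a}}{|s|^2}-\frac{\pa|s|^2\wedge\bar\pa|s|^2}{|s|^4}\right),\qquad
\Psi=\sum_{l=0}^{k-1}\Omega^l\wedge(N\om)^{k-1-l}.
\]
The Poincar\'e--Martinelli formula \cite{GK} states that
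\[
\pi^k[Z_s]-(N\om)^k=dd^c(\varphi\Psi)=d(d^c\varphi\wedge\Psi).
\]
Up to constants, $\pi^kn!\,X_N(\chi)$ is therefore equal to
\begin{equation}\label{PM}
\int_K\varphi\,\Psi\wedge dd^c\chi\wedge\om^n\qquad\text{or}\qquad\int_{\pa U}d^c\varphi\wedge\Psi\wedge\om^n ,
\end{equation}
for smooth and volume statistics respectively.

To justify the second formula, approximate $1_U$ by smooth functions of the signed distance to $\pa U$. The form $d^c\varphi\wedge\Psi$ is almost surely continuous at any given point, and for fixed $N$ it is bounded in $L^q(\PP)$ on $K_1$ by Lemma \ref{moment}. So it is continuous with values in $L^1(\PP)$, and the integrals converge to the boundary integral. The statistics converge as well, because $Z_s\cap\pa U$ almost surely has zero volume. Indeed, this holds in the Gaussian ensemble, whose expected zero current is smooth, and hence for any law with a density.

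The coefficients of $\Omega/N$ and $d^c\varphi/\sqrt N$ are fixed phase-invariant functions of $J$, bounded by $C|f'|^2/|f|^2$ and $C|f'|/|f|$. The integrals \eqref{PM} are thus $N^{k-m-1}$ and $N^{k-m}$ times local statistics. In each case this factor is $(a_N/A)^{1/2}$.
\end{proof}

\section{The variance: Proof of Theorem \ref{variance}}

\subsection{Comparison with the Gaussian ensemble}

\begin{prop}\label{compare}
For every local statistic $Y$ there is $c>0$ such that
\[
\var Y=\var_GY+\kappa\sum_\io\beta_\io^2+O(AN^{-c}),\qquad \beta_\io=\E_G\big[(|g_\io|^2-1)Y\big].
\]
\end{prop}

\begin{proof}
Fix an integer $P\geq4$ with $\eta^{P-1}\le N^{-m-1}$, and then a small $\ep>0$. We write $U\lesssim V$ for $|U|\le CN^{C_1\ep}V$, where $C_1$ does not depend on $\ep$.

The event $|J(z)|>N^\ep$ has probability $O(N^{-\infty})$. By Lemma \ref{moment} and H\"older's inequality, replacing $F_z$ by $F_z1_{|y|\le N^\ep}$ changes $Y$ by $O(N^{-\infty})$ in $L^2$, in both ensembles. We make this replacement. Then $F_z$ is Lebesgue integrable, and its Fourier transform
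\[
\check F_z(\la)=(2\pi)^{-2k(m+1)}\int F_z(y)\,e^{-i\Re(\la\cdot y)}\,dy
\]
satisfies $\check F_z\lesssim1$. The variance of $Y$ is the integral over $K\times K$ of
\[
\mathcal K(z,w)=\cov\big(F_z(J(z)),F_w(J(w))\big).
\]
We split the integral into three ranges of $\rho$.

\smallskip
\emph{Step 1: $\rho\le N^{-\ep}$.} By Lemma \ref{moment}, this range contributes $O(AN^{-\ep/2})$ in both ensembles.

\smallskip
\emph{Step 2: $N^{-\ep}<\rho\le N^\ep$.} For all $\rho>N^{-\ep}$, Lemmas \ref{nondeg} and \ref{density}(i) allow Fourier inversion and show that large frequencies are negligible:
\begin{equation}\label{fourier}
\mathcal K(z,w)=\iint_{|\la|,|\la'|\le N^{4\ep}}\check F_z(\la)\check F_w(\la')\big[\Phi_{z,w}(\la,\la')-\Phi_z(\la)\Phi_w(\la')\big]\,d\la\,d\la'+O(N^{-\infty}).
\end{equation}
In this region of frequencies, $x_\io\lesssim\eta$ and $\sum|x_\io|^2\lesssim1$. The logarithm of the characteristic function of one coefficient is
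\begin{equation}\label{cumul}
\Lambda(x)=\sum_{2\le a+b\le P}\frac{(i/2)^{a+b}}{a!\,b!}\,\kappa_{ab}\,x^a\bar x^b+O(|x|^{P+1}),
\end{equation}
where the $\kappa_{ab}$ are the joint cumulants of the coefficient and its conjugate. In particular $\kappa_{22}=\kappa+O(t^2)$. By \eqref{pseudo}, the quadratic part of $\log\Phi_{z,w}=\sum\Lambda(x_\io)$ is $-\frac14\|x\|^2+O(N^{-\infty})$. Hence
\begin{equation}\label{BE}
\Phi_{z,w}-\Phi^G_{z,w}\lesssim\eta,\qquad \Phi_z-\Phi_z^G\lesssim\eta .
\end{equation}
So $\mathcal K-\mathcal K^G\lesssim\eta$. The pairs with $\rho\le N^\ep$ have measure $\lesssim A$, and their contributions in the two ensembles differ by $\lesssim\eta A$.

\smallskip
\emph{Step 3: $\rho>N^\ep$.} Put $u_\io=\la\cdot J_\io(z)$ and $v_\io=\la'\cdot J_\io(w)$. Then
\[
\Phi_{z,w}=\Phi_z\Phi_w\,e^\Gamma,\qquad \Gamma=\sum_\io\big[\Lambda(u_\io+v_\io)-\Lambda(u_\io)-\Lambda(v_\io)\big].
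\]
Insert \eqref{cumul}. The quadratic terms are $O(N^{-\infty})$, by (S1) and \eqref{pseudo}. The Taylor remainder is $\lesssim N^{-m-1}$, and its total contribution is $\lesssim A^2N^{-m-1}\le A/N$. What is left is a linear combination $\Gamma_0$, with bounded coefficients, of kernels
\[
H(z,w)=\sum_\io U_\io(z)V_\io(w).
\]
Here $U_\io$ is a monomial of degree $p\ge1$ in $u_\io,\bar u_\io$, the factor $V_\io$ is a monomial of degree $q\ge1$ in $v_\io,\bar v_\io$, and $3\le p+q\le P$. We claim that for fixed $\la,\la'$,
\begin{gather}
H\lesssim\eta^{p+q-2},\qquad \iint|H|^2\,d\mu\,d\mu\lesssim\eta^2A,\label{HS}\\
\iint\psi(z)H(z,w)\psi'(w)\,d\mu\,d\mu\lesssim\eta^{(p-2)_++(q-2)_+}A\,\|\psi\|_\infty\|\psi'\|_\infty .\label{bilinear}
\end{gather}

The pointwise bound follows from \eqref{deloc}. If $p=1$, Lemma \ref{bessel} gives $\int|H|^2d\mu(z)\lesssim\sum|V_\io(w)|^2\lesssim\eta^2$, and the case $q=1$ is symmetric. If $p,q\ge2$, then $H\lesssim\eta^2$ and $\iint|H|\lesssim\sum b_j^2\le CA$. This proves \eqref{HS}. For \eqref{bilinear}, it suffices by Cauchy--Schwarz in $\io$ to show that
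\[
\sum_\io\Big|\int\psi\,U_\io\,d\mu\Big|^2\lesssim\eta^{2(p-2)_+}A\,\|\psi\|_\infty^2 .
\]
For $p=1$ this is Lemma \ref{bessel}. For $p\ge2$ it follows from $\int|U_{(a,j)}|\,d\mu\lesssim\eta^{p-2}b_j$.

Now expand $e^{\Gamma_0}-1=\Gamma_0+O(|\Gamma_0|^2)$ in \eqref{fourier}. Each of the following changes costs $\lesssim\eta A$ after integration over $z,w,\la,\la'$:
\begin{itemize}
\item dropping $O(|\Gamma_0|^2)$, by the second bound in \eqref{HS};
\item extending the integral of the term linear in $\Gamma_0$ to all of $K\times K$, by the first bound in \eqref{HS};
\item dropping the kernels with $p\ge3$ or $q\ge3$, by \eqref{bilinear};
\item replacing $\Phi_z\Phi_w$ by $\Phi_z^G\Phi_w^G$, by \eqref{BE} and \eqref{bilinear}.
\end{itemize}
The function $\check F_z\Phi_z^G$ is invariant under $\la\mapsto e^{i\vartheta}\la$. So the $\la$-integral annihilates $u_\io$, $\bar u_\io$, $u_\io^2$ and $\bar u_\io^2$, and the same holds for $\la'$. The only kernel that remains is $\sum|u_\io|^2|v_\io|^2$, whose coefficient in $\Gamma_0$ is $\kappa_{22}/16$.

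Finally, $\E[(|g|^2-1)e^{i\Re(ug)}]=-\frac14|u|^2e^{-|u|^2/4}$ for a standard complex Gaussian $g$. Therefore
\[
-\frac14\int_K\int_{|\la|\le N^{4\ep}}\check F_z\,\Phi_z^G\,|u_\io|^2\,d\la\,d\mu(z)=\beta_\io+O(N^{-\infty}).
\]
Since $\sum\beta_\io^2\lesssim A$, the range $\rho>N^\ep$ contributes $\kappa\sum\beta_\io^2$, up to an error $\lesssim(\eta+N^{-1})A$. In the Gaussian ensemble $\Gamma_0=0$. The proposition follows when $\ep$ is small enough.
\end{proof}

The variables $|g_\io|^2-1$ are orthonormal, so $\sum\beta_\io^2\le\var_GY$. Consequently
\begin{equation}\label{dominate}
\var Y\le(1+|\kappa|)\var_GY+o(A)
\end{equation}
for every local statistic.

\subsection{Evaluation of the correction}

In this subsection the coefficients are Gaussian. The expected zero current of one section, on $M$ or on any submanifold, is $\frac1\pi(N\om+dd^c\log\Pi_N)$; see \cite{SZ1,SZ5}. By independence,
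\[
\E_G[X_N(\chi)\mid s_1]=\int_{Z_{s_1}}\chi\,\Xi,\qquad \Xi=\frac1{\pi^{k-1}n!}(N\om+dd^c\log\Pi_N)^{k-1}\wedge\om^n .
\]
The form $\Xi$ is closed, and by (S3),
\begin{equation}\label{Xi}
\Xi=\sqrt{c_{mk}/k}\;N^{k-1}\left(\frac{\om^{m-1}}{(m-1)!}+O(N^{-1})\right).
\end{equation}

We use the Laguerre expansion $\log|g|^2=\const-\sum_{q\ge1}L_q(|g|^2)/q$, as in \cite{ST}. With the Poincar\'e--Lelong formula, it shows that the component of $\E_G[X_N\mid s_1]$ in the Wiener chaos of order $2q$ is
\[
W_q=-\frac1{\pi q}\int_M\chi\,dd^cL_q\big(|s_1|^2/\Pi_N\big)\wedge\Xi .
\]
For $\chi=1_U$ this follows by approximation. The covariance of $L_q(|s_1|^2/\Pi_N)$ at $z$ and $w$ is $P_N(z,w)^{2q}$. Integrate by parts, and use (S1), (S2) and \eqref{Xi}. For a smooth statistic the resulting local integral is $\int_{\C^m}e^{-qN|v|^2}dv$. For a volume statistic it is the integral over $\mathbb R^{2m-1}$ of the mixed normal derivative $2qNe^{-qN|v|^2}$. Thus $k\var_GW_q=(v_q(\chi)+o(1))\,a_N$, where
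\begin{equation}\label{vq}
v_q(\chi)=\frac{c_{mk}\,\pi^{m-2}}{16\,q^{m+2}}\,\|\Delta\chi\|_2^2,\qquad
v_q(1_U)=\frac{c_{mk}\,\pi^{m-5/2}}{8\,q^{m+1/2}}\vol_{2m-1}(\pa U)
\end{equation}
in the two cases. For $k=1$ these are the terms of the zeta series in \cite{SZ4}.

The second chaos is $W_1=\sum_{j,l}T_{jl}(g_{1j}\bar g_{1l}-\delta_{jl})$, where $T=T(\chi)$ is the Hermitian matrix
\[
T_{jl}=\frac1\pi\int_M\chi\,dd^c\big(h^N(S_j,S_l)/\Pi_N\big)\wedge\Xi .
\]
Hence $\var_GW_1=\sum|T_{jl}|^2$ and $\E_G[(|g_{aj}|^2-1)X_N]=T_{jj}$. Propositions \ref{local} and \ref{compare} now give
\begin{equation}\label{varT}
\var X_N=\var_GX_N+\kappa k\sum_jT_{jj}^2+O(a_NN^{-c}).
\end{equation}
Integration by parts turns $T_{jl}$ into an integral over $K$ of a sesquilinear expression in $J_j$ and $J_l$. Together with (S3) and \eqref{Xi}, this shows that
\begin{gather}
|T_{jj}|\le C(a_N/A)^{1/2}\,b_j,\label{Tb}\\
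T_{jj}=\sqrt{c_{mk}/k}\;\frac{\pi^{m-1}}4N^{k-1-m}\int_M\chi\,\Delta|S_j|^2\,dV+O\big(N^{-1}(a_N/A)^{1/2}\,b_j\big).\notag
\end{gather}
Since $\sum b_j^2\le CA$, we obtain $k\sum T_{jj}^2=c_{mk}N^{2k-2}Q_N(\chi)+O(a_N/N)$. This proves the formula of Theorem \ref{variance}. The upper bound on the variance follows from \eqref{dominate}.

For the lower bound, note that $W_1$, $W_2$ and their analogues for $s_2,\dots,s_k$ are projections of $X_N$ onto mutually orthogonal subspaces. So \eqref{varT} gives
\[
\var X_N\ge k\var_GW_2+k\Big(\sum_{j,l}|T_{jl}|^2+\kappa\sum_jT_{jj}^2\Big)-o(a_N).
\]
If $\tau=0$, then $\kappa\ge-1$ and the bracket is nonnegative. If $\tau\ne0$, then $\kappa\ge-2$, and $\sum_{j,l}T_{jl}^2=O(N^{-\infty})$ by \eqref{pseudo}. In that case
\[
\sum_jT_{jj}^2\le\sum_{j,l}(\Re T_{jl})^2=\frac12\sum_{j,l}|T_{jl}|^2+O(N^{-\infty}).
\]
In both cases $\liminf a_N^{-1}\var X_N\ge v_2(\chi)>0$. \qed

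\section{Asymptotic normality: Proof of Theorem \ref{AN}}\label{s-normal}

By Proposition \ref{local} and the lower bound just proved, Theorem \ref{AN} is a consequence of the following statement.

\begin{prop}\label{clt}
For every local statistic $Y$ we have $\var Y=O(A)$, and for every real $r$,
\[
\E\exp\left(ir\,\frac{Y-\E Y}{\sqrt A}\right)-\exp\left(-\frac{r^2\var Y}{2A}\right)\longrightarrow0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to polynomials.} Put $\|F\|_*=\int|F(y)|\,e^{-3|y|^2/4}\,dy$. By (S1) and (S2), there is $\rho_0$ such that for $\rho\ge\rho_0$ the Gaussian joint density of $(J(z),J(w))$ differs from the product of its marginals by at most $Ce^{-c\rho}e^{-3(|y|^2+|\tilde y|^2)/4}$ at the point $(y,\tilde y)$. To see this, differentiate the density with respect to the off-diagonal block of the covariance matrix. Hence
\begin{equation}\label{gausscov}
\big|\cov_G\big(F(J(z)),F(J(w))\big)\big|\le Ce^{-c\rho}\|F\|_*^2\qquad(\rho\ge\rho_0).
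\end{equation}
With Lemma \ref{moment} and \eqref{dominate}, this gives $\var Y=O(A)$.

For each of the admissible functions $F=F_l$ defining $Y$, write
\[
F=\mathsf P+F'+F'',\qquad F'=F1_{|F|>R},\qquad F''=F1_{|F|\le R}-\mathsf P,
\]
where $\mathsf P$ is a real phase-invariant polynomial. As $R\to\infty$ we have $\|F'\|_*\to0$. By Lemma \ref{moment} and H\"older's inequality, the covariances of $F'$ for $\rho\le\rho_0$ are at most $CR^{-c}\rho_1^{-2m+3/2}$. So the Gaussian variance of the statistic formed with $F'$ is an arbitrarily small multiple of $A$ when $R$ is large.

For fixed $R$, choose $\mathsf P$ so that $F''$ is small in $L^2(e^{-|y|^2}dy)$. Then $\|F''\|_*$ is small. The covariances of $F''$ for $\rho\le\rho_0$ are also small for large $N$, by (S2) and Cauchy--Schwarz.

By \eqref{dominate}, it follows that $Y$ can be approximated by polynomial local statistics $Y'$ with $\limsup A^{-1}\var(Y-Y')$ arbitrarily small. It therefore suffices to treat polynomials, and to show that the cumulant of $Y$ of each order $p\ge3$ is $o(A^{p/2})$.

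\smallskip
\emph{Step 2: diagrams.} By multilinearity, consider the joint cumulant of $p$ integrals, each of a bounded function times a monomial of even degree in the entries of $J(z_i)$ and their conjugates. Call the factors of the $i$-th monomial the \emph{legs} at vertex $i$. By the Leonov--Shiryaev formula \cite{LS}, the cumulant is a finite sum over the partitions of the legs that connect all $p$ vertices. Singleton blocks contribute zero. Any other block contributes a cumulant $\kappa_{ab}$ times a sum, over a single index $\io$, of the product of the corresponding entries of the $J_\io(z_i)$ or their conjugates.

Fix such a partition. A block contained in the vertex $i$ contributes a bounded function of $z_i$, which is $O(\eta)$ if the block has at least three legs. Absorb these functions into the weight $\psi_i(z_i)$. The remaining $q_i\ge1$ legs at $i$ define a tensor
\[
\mathsf T_i=\int\psi_i(z)\,u_i(z)\,d\mu(z)\in(\ell^2)^{\otimes q_i},
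\]
with $u_i$ as in Lemma \ref{bessel}. That lemma gives the following bounds, in which $\|\cdot\|$ is the $\ell^2$ norm.
\begin{enumerate}
\item[(a)] $\|\mathsf T_i\|\le C\sqrt A$.
\item[(b)] If $q_i=1$, then $\|\mathsf T_i\|\le C\eta\sqrt A$. Indeed, the monomial has even degree, so some block contained in the vertex has odd size.
\item[(c)] If the legs are divided into two nonempty groups, then the resulting matrix has operator norm at most $C$. This follows from the first inequality of Lemma \ref{bessel}, applied to each group, and Cauchy--Schwarz.
\end{enumerate}

The contribution of the partition is a bounded multiple of $\sum\prod_i\mathsf T_i$. The sum is over one index for each remaining block, and every index occurs in at least two tensors. Summing one index at a time by Cauchy--Schwarz bounds any such expression by the product of the $\ell^2$ norms of the tensors. If some $q_i=1$, we obtain $O(\eta A^{p/2})$.

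Otherwise, take two tensors that share an index, say $\mathsf T_1$ and $\mathsf T_2$. Multiply them and sum over the indices that occur in no other tensor, obtaining a tensor $\mathsf T_{12}$. We claim that $\|\mathsf T_{12}\|\le C\|\mathsf T_2\|$, possibly after exchanging the labels.

Suppose first that some shared index $\io$ is not summed. For fixed $\io$, the slices satisfy $\|\mathsf T_{12}[\io]\|\le\|\mathsf T_1[\io]\|\,\|\mathsf T_2[\io]\|$. Since $\|\mathsf T_1[\io]\|\le C$ by (c), the claim follows. Suppose next that all shared indices are summed. The diagram is connected and $p\ge3$, so one of the two tensors, say $\mathsf T_1$, has an unshared index. Then $\mathsf T_{12}$ is obtained by applying to $\mathsf T_2$ a submatrix of one of the matrices in (c), and the claim follows again.

We are left with $p-1$ tensors of norm $O(\sqrt A)$, in which every index again occurs at least twice. The contribution is $O(A^{(p-1)/2})$. Thus the cumulant of order $p$ is $O\big((\eta+A^{-1/2})A^{p/2}\big)$, and the proof is complete.
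\end{proof}

\section{The quantum variance: Proof of Corollaries \ref{QE}--\ref{toric} and Theorem \ref{number}}

\begin{proof}[Proof of Corollary \ref{QE}]
For smooth $\chi$ we have $\int\chi\Delta|S_j|^2dV=\int(\Delta\chi)|S_j|^2dV$, and every smooth function of mean zero is a Laplacian. The first assertion therefore follows from Theorem \ref{variance}, since $\mathcal C^3$ functions can be approximated in $\mathcal C^2$ by smooth ones.

For a volume statistic, Cauchy's estimates give $b_j\le C\int_{V_N}|S_j|^2dV$, where $V_N$ is the $N^{-1/2}$-neighborhood of $\pa U$. Unique ergodicity implies that $\max_jb_j\to0$. So $\sum b_j^2=o(A)$, and we conclude by \eqref{varT} and \eqref{Tb}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toric}]
The monomials have distinct torus weights. Hence $T(\chi^\circ)$ is diagonal, and it is the diagonal part of $T(\chi)$. For a smooth $\chi$, or for $\chi=1_U$ with $U$ invariant, we get
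\[
k\sum_jT_{jj}^2=k\sum_{j,l}|T_{jl}(\chi^\circ)|^2=\big(v_1(\chi^\circ)+o(1)\big)a_N .
\]
Parts (ii) and (iii) follow from \eqref{vq} and \eqref{varT}.

For (i), fix $\ep>0$. Write $\pa U=K'\cup K''$, where $K''$ has area at most $\ep$ and $K'$ is a compact set at no point of which the orbit is tangent to $\pa U$. Split $b_j=b_j'+b_j''$ accordingly. Then $\sum(b_j'')^2\le C\sum b_j''\le C\ep A$.

Near each point of $K'$, some one-parameter subgroup of the torus is transverse to $\pa U$, and $|J_j|^2$ is constant along its orbits. By compactness,
\[
b_j'\le C_\ep\,N^{m-1/2}\int_M|J_j|^2\,dV\le C_\ep N^{-1/2}.
\]
The last inequality is Lemma \ref{bessel} for the measure $N^mdV$. Thus $\sum b_j^2=o(A)$, and (i) follows from \eqref{varT} and \eqref{Tb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{number}]
Parts (i) and (ii) are the case $m=k=1$ of Corollary \ref{toric} and Theorem \ref{AN}.

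For (iii), consider the arc
\[
K_N=\{re^{i\vartheta}:N^{-2/5}\le\vartheta\le\pi-N^{-2/5}\}.
\]
For $z,w\in K_N$ we have $\rho(z,\bar w)\ge cN^{1/10}$, so \eqref{pseudo} holds on $K_N$. Lemmas \ref{decay}, \ref{density} and \ref{moment} and Propositions \ref{compare} and \ref{clt} use the hypotheses on $K$ only through \eqref{growth}, \eqref{deloc}, \eqref{pseudo} and the distance to the coordinate points. They therefore apply to $K_N$, with $A=\sqrt N$.

Let $W$ and $\wt W$ be the increments along $K_N$ of the arguments of $p_N$ and of the smoothed polynomial, divided by $2\pi$. Set $W=0$ if $p_N$ vanishes on $K_N$. Both are $O(N)$, and $\wt W$ is a constant plus the local statistic $\frac1\pi\int_{K_N}d^c\varphi$.

Let $\gcal$ be the event that all $|\xi_j|,|g_j|\le N$ and $|f|\ge\theta=N^{-B/3}$ on $K_N$. The net argument of Lemma \ref{stable} gives $\PP(\gcal^c)=O(N^{C_0}\theta)$. On $\gcal$ we have $|W-\wt W|\le1$. Since $p_N$ is real, $\ncal_N^U-2W$ is $(2\pi)^{-1}$ times the increment of $\arg p_N$ along the two short arcs of $\pa U$ through $\pm r$, indented inwards at any zeros.

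Take a disc of radius $CN^{-2/5}$ about an endpoint $z_0$ of one of these arcs, with $C$ so large that the arc lies in the concentric disc of one quarter the radius. Let $\ell_N$ be the complex affine function whose real part is the first-order Taylor polynomial of $\frac N2\log(1+|z|^2)$ at $z_0$. On $\gcal$, the function $q_N=p_Ne^{-\ell_N}$ satisfies
\[
\log\max|q_N|-\log|q_N(z_0)|=O(N^{1/5}),
\]
the maximum being taken over the disc. By Jensen's formula, $q_N$ has $O(N^{1/5})$ zeros in the disc of half the radius. After dividing them out, the Borel--Carath\'eodory inequality shows that the increment of $\arg q_N$ along the short arc is $O(N^{1/5})$. For large $B$ it follows that
\begin{equation}\label{half}
\big\|\ncal_N^U-2\wt W-\const\big\|_{L^2}=O(N^{1/5})=o(N^{1/4}).
\end{equation}

In the complex Gaussian ensemble, the integrand of $\wt W$ is stationary under rotations of the circle. Its covariance is controlled by Lemma \ref{moment} and \eqref{gausscov}. Hence
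\[
\var_G\wt W=\big(\tfrac12+o(1)\big)\var_G\ncal_N^U .
\]
By rotation invariance, the coefficients $\beta_j$ of $\wt W$ are $\frac12+O(N^{-2/5})$ times those of $\ncal_N^U$, with a factor independent of $j$. Proposition \ref{compare} now gives
\[
\var(2\wt W)=2\var_G\ncal_N^U+\kappa\sum_jT_{jj}^2+o(\sqrt N)
=\sqrt N\left[\frac{2\zeta(3/2)+\kappa}{8\pi^{3/2}}\,\mathrm{Length}(\pa U)+o(1)\right].
\]
Here $\kappa=\E\xi^4-3\ge-2$, so the leading constant is positive. Part (iii) follows from Proposition \ref{clt} and \eqref{half}.
\end{proof}

\end{document}
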